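\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\G}{\mathcal G}
\newcommand{\En}{\mathcal E}
\newcommand{\cell}{\mathsf C}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Influences of Slabs]{Influences of Slabs: Variance and Concentration in First-Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

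\begin{abstract}
Benjamini, Kalai and Schramm used an inequality on influences to show that in first-passage percolation on $\Z^d$, the passage time to a point at distance $N$ has variance $O(N/\log N)$. We prove the bound $O(Ne^{-c\sqrt{\log N}})$, in every dimension $d\ge2$ and every direction, for all i.i.d.\ weights bounded away from zero and infinity. Nothing is assumed about the limit shape. We then show that the passage time is concentrated within $\sqrt N e^{-c\sqrt{\log N}}$ of the time constant, so that the error in the shape theorem at time $t$ is $o(\sqrt t)$. The proof follows the total influence of a family of parallel slabs as the slabs become thicker, and does not use hypercontractivity.
\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
Let $\omega=(\omega_e)_{e\in E}$ be a countable family of independent random variables, and let $f=f(\omega)$ be square integrable. For $S\subseteq E$, write $\omega_S=(\omega_e)_{e\in S}$. The \emph{influence} of $S$ on $f$ is
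\[
I_S(f):=\E\big[\var(f\mid\omega_{S^c})\big].
\]
\end{definition}

By the Efron--Stein inequality~\cite{ES}, $\var f\le\sum_S I_S(f)$ whenever $S$ runs over a partition of $E$. Two basic results describe when this inequality is wasteful on the discrete cube. Talagrand's inequality~\cite{Tal94} gains a logarithmic factor if the influences are small. The Benjamini--Kalai--Schramm (BKS) noise sensitivity theorem~\cite{BKS99,KK} controls the low levels of the Fourier expansion by the sum of the squared influences. Keller, Mossel and Sen~\cite{KMS} extended the second result to Gaussian space. They observed that their reduction does not reach general product spaces, and they asked for applications and for a better understanding of influences in such spaces.

This paper concerns one of the best known applications of influences, the fluctuations of first-passage percolation. We go beyond the logarithmic gain by working in a product space whose coordinates are entire slabs of the lattice.

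\begin{definition}
Let $d\ge2$ and $0<a<b<\infty$. Give the nearest-neighbor edges $e$ of $\Z^d$ i.i.d.\ weights $\omega_e$, with an arbitrary law on $[a,b]$. The time $T(\gamma)$ of a walk $\gamma$ is the sum of the weights along it. The \emph{passage time} $T(u,v)$ is the least time of a walk from $u$ to $v$, and a minimizing walk is a \emph{geodesic}. The \emph{time constant} is the norm $\mu$ on $\R^d$ satisfying $\mu(z)=\lim_k \E T(0,kz)/k$ for $z\in\Z^d$.
\end{definition}

Throughout, $|\cdot|$ is the supremum norm, and $c,C$ are positive constants that depend only on $d$ and the law of the weights. The following estimates at the diffusive scale are due to Kesten~\cite{Kesten} and Alexander~\cite{Alexander}; see also~\cite{Tal95} and~\cite[Chapter 3]{ADH}.

\begin{theorem}[Kesten, Alexander]\label{thm:KA}
For all $z\in\Z^d\setminus\{0\}$ and $s\ge0$,
\begin{gather*}
\prob\big(|T(0,z)-\E T(0,z)|\ge s|z|^{1/2}\big)\le Ce^{-cs},\\
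\mu(z)\le \E T(0,z)\le\mu(z)+C|z|^{1/2}\log(2|z|).
\end{gather*}
\end{theorem}

The true variance is expected to be of order $|z|^{2/3}$ for $d=2$. The first sublinear bound was derived in~\cite{BKS03} from Talagrand's inequality.

\begin{theorem}[Benjamini--Kalai--Schramm]\label{thm:BKS}
If the weights are uniform on $\{a,b\}$, then $\var\,T(0,x)\le C|x|/\log|x|$ for $|x|\ge2$.
\end{theorem}

Bena\"im and Rossignol~\cite{BR} and Damron, Hanson and Sosoe~\cite{DHS14,DHS15} extended Theorem~\ref{thm:BKS} to general weights and proved exponential tails at the same scale. As far as we know, the order $|x|/\log|x|$ has not been improved on $\Z^d$, except in special situations such as directions inside an oriented percolation cone. Basu, Sidoravicius and Sly~\cite{BSS1,BSS2} obtained a polynomial improvement for rotationally invariant models in the plane. There the limit shape is a disc, whereas on $\Z^d$ its curvature is unknown.

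\medskip

Our first result improves Theorem~\ref{thm:BKS} by more than any power of the logarithm.

\begin{theorem}\label{thm:var}
For every $x\in\Z^d$ with $|x|\ge2$,
\[
\var\,T(0,x)\le C|x|\,e^{-c\sqrt{\log|x|}}.
\]
\end{theorem}

Our second result bounds the random and the nonrandom fluctuations together.

\begin{theorem}\label{thm:conc}
For every $x\in\Z^d$ with $|x|\ge2$,
\[
\prob\Big(|T(0,x)-\mu(x)|\ge |x|^{1/2}e^{-c\sqrt{\log|x|}}\Big)\le Ce^{-c\log^2|x|}.
\]
Moreover, $0\le\E T(0,x)-\mu(x)\le C|x|^{1/2}e^{-c\sqrt{\log|x|}}$.
\end{theorem}

\begin{corollary}\label{cor:shape}
Let $r(t)=t^{1/2}e^{-c\sqrt{\log t}}$. Almost surely, for all large $t$, the following inclusions hold in $\Z^d$:
\[
\{z:\mu(z)\le t-r(t)\}\subseteq\{z:T(0,z)\le t\}\subseteq\{z:\mu(z)\le t+r(t)\}.
\]
\end{corollary}

The best error term previously known to us is of order $\sqrt{t\log t}$; see~\cite{DK,Tessera}. Our bounds still fall short of the polynomial improvement that is conjectured.

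\medskip

Here is the idea of the proof. Cut the lattice into parallel slabs of thickness $r$, and let $V(r)$ be the sum of their influences on $T(0,x)$. Then $\var\,T(0,x)\le V(r)\le C|x|$. Merging thin slabs into thick ones halves $V$, up to the contribution of the first level of the Hoeffding decomposition. That level is bounded by a sum of squared influences, which is small if the location of the geodesic inside a thick slab is hard to predict. We obtain this unpredictability by replacing the passage time with a free energy, and translating part of the slab sideways. We do not know how far a geodesic wanders, nor how far it can be moved at small cost. Convexity of $\mu$ shows, however, that the second distance at one scale is much larger than the first distance at a smaller scale, and this is enough.

Several ingredients have earlier sources. Averaging over translations comes from~\cite{BKS03}, and the use of the convex geometry of $\mu$ to control geodesics from~\cite{Alexander,NP}. The link between variance and the overlap of geodesics is developed by Chatterjee~\cite{Chatterjee}, and is exploited over many scales in~\cite{BSS2}. Bounding the spectral weight of isolated blocks by squared influences is in the spirit of Garban, Pete and Schramm~\cite{GPS}. Theorem~\ref{thm:KA} is the only estimate on first-passage percolation that we use.

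\medskip

In Section~\ref{sec:functional} we state a functional version of Theorem~\ref{thm:var} and reduce it to an estimate for one slab. Section~\ref{sec:smooth} constructs the free energy, and Section~\ref{sec:spread} proves the estimate. Theorem~\ref{thm:conc} and Corollary~\ref{cor:shape} are deduced in Section~\ref{sec:conc}. Section~\ref{sec:open} lists some open problems.

\section{A Functional Variance Bound}\label{sec:functional}

Theorem~\ref{thm:var} is the case $J=\R$, $\Phi(t)=t$ of the following statement.

\begin{theorem}\label{thm:func}
Let $x\in\Z^d$, $N=|x|\ge2$ and $T=T(0,x)$. Let $J\subseteq\R$ be an interval, and let $\Phi:\R\to\R$ be nondecreasing, $1$-Lipschitz, and constant on each component of $\R\setminus J$. Then
\[
\var\,\Phi(T)\le CNe^{-c\sqrt{\log N}}\;\prob\big(\dist(T,J)\le N^{0.46}\big)+Ce^{-c\log^2N}.
\]
\end{theorem}

We may assume that $N$ is large. Set
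\[
L=\log^2N,\qquad q=2^{\lceil\sqrt{\log N}\,\rceil}.
\]
Every fixed power of $L$ is $o(q)$, and every fixed power of $q$ is $N^{o(1)}$. A quantity is \emph{negligible} if it is at most $Ce^{-cL}$; this property survives multiplication by a fixed power of $N$. Let $\Lambda=\{z\in\Z^d:|z|\le N^2\}$, and let $\G$ be the event
\begin{equation}\label{eq:good}
|T(u,v)-\mu(v-u)|\le L\sqrt{|v-u|}\qquad\text{for all }u,v\in\Lambda.
\end{equation}
By Theorem~\ref{thm:KA} and a union bound, $\prob(\G^c)$ is negligible.

We have $a\|z\|_1\le\mu(z)\le b\|z\|_1$, and a geodesic from $u$ to $v$ has at most $C|v-u|$ edges. Ties between optimal paths are always broken by taking the lexicographically first sequence of steps. This rule commutes with translations.

\subsection{Levels and slabs}

We first choose a direction in which geodesics from $0$ to $x$ make steady progress.

\begin{lemma}\label{lem:level}
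After applying a symmetry of the lattice to $x$, there are a linear functional $g\le\mu$ with $g(x)=\mu(x)$ and an index $k$ such that $h(z)=z_1+\dots+z_k$ satisfies
\[
|z|\le h(z)+\frac da\,\big(\mu(z)-g(z)\big)\qquad\text{for all }z\in\R^d.
\]
\end{lemma}

\begin{proof}
Let $g$ be a supporting functional of $\mu$ at $x$. The norm $\mu$ is invariant under permutations and sign changes of the coordinates, so we may assume that the coefficients of $g$ satisfy $g_1\ge\dots\ge g_d\ge g_{d+1}:=0$. Since $g_1\|x\|_1\ge\mu(x)$, we have $g_1\ge a$. Choose $k$ with $g_k-g_{k+1}\ge a/d$.

Write $h_j(z)=z_1+\dots+z_j$, and let $z^*$ be the decreasing rearrangement of $(|z_1|,\dots,|z_d|)$. Then $\mu(z)=\mu(z^*)\ge g(z^*)$ and $h_j(z^*)\ge h_j(z)$ for all $j$. Hence
\[
\mu(z)-g(z)\ge\sum_j(g_j-g_{j+1})\big(h_j(z^*)-h_j(z)\big)\ge\frac ad\big(|z|-h_k(z)\big).\qedhere
\]
\end{proof}

We call $h(z)$ the \emph{level} of $z$. A lattice step changes the level by at most one, and $N\le h(x)\le dN$. Let $y=(0,1,0,\dots,0)$ if $k=1$ and $y=(1,-1,0,\dots,0)$ otherwise. Thus $|y|=1$ and $h(y)=0$.

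The level of an edge is the smaller of the levels of its endpoints. An \emph{$r$-slab} is the set $S$ of all edges with level in $[S^-,S^+)$, where $S^-\in r\Z$ and $S^+=S^-+r$. It is \emph{interior} if $0\le S^-$ and $S^+\le h(x)$.

\begin{lemma}\label{lem:walk}
Assume $\G$, and let $\gamma$ be a walk from $0$ to $x$ with $T(\gamma)\le T+\sqrt N$.
\begin{enumerate}
\item[(i)] If $\gamma$ visits $p$ and later $p'$, then $|p'-p|\le h(p'-p)+N^{0.55}$. In particular, the level never drops by more than $N^{0.55}$ along $\gamma$.
\item[(ii)] For $r\ge N^{0.55}$, at most $Cr$ steps of $\gamma$ have their level in any given interval of length $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The walk has at most $CN$ steps, so it stays in $\Lambda$. We have $T(0,p)+T(p,p')+T(p',x)\le T+\sqrt N$, and so \eqref{eq:good} gives
\[
\mu(p)+\mu(p'-p)+\mu(x-p')\le\mu(x)+CL\sqrt N.
\]
Subtracting $g(x)$ and using $g\le\mu$, we get $(\mu-g)(p'-p)\le CL\sqrt N$. Now (i) follows from Lemma~\ref{lem:level}.

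The part of $\gamma$ between $p$ and $p'$ takes time at most $T(p,p')+\sqrt N$, so it has at most $C(|p'-p|+\sqrt N)$ steps. Apply this and (i) to the start of the first step and the end of the last step counted in (ii).
\end{proof}

\subsection{Merging slabs}

Let $\ell$ be a power of $q^{85}$, and let $n=q^{85}\ell$. Suppose that
\begin{equation}\label{eq:range}
N^{0.6}\le\ell<n\le N^{0.9}.
\end{equation}
(We make no attempt to optimize the exponents.) For an $n$-slab $S$, define the random variable
\[
W_S(f)=\sum_{A\subset S}\var\Big(\E[f\mid\omega_{S^c},\omega_A]\;\Big|\;\omega_{S^c}\Big),
\]
where $A$ runs over the $\ell$-slabs in $S$.

\begin{lemma}\label{lem:hoeffding}
For square integrable $f$ and $\tilde f$,
\begin{gather*}
I_S(f)\le\frac12\sum_{A\subset S}I_A(f)+\frac12\,\E W_S(f),\\
W_S(f)\le\var(f\mid\omega_{S^c}),\qquad
W_S(f)\le2W_S(\tilde f)+2\,\E[(f-\tilde f)^2\mid\omega_{S^c}].
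\end{gather*}
\end{lemma}

\begin{proof}
Condition on $\omega_{S^c}$, and let $f=\sum_Uf_U$ be the Hoeffding decomposition with respect to the independent variables $\omega_A$. The variance of $f$ is $\sum_{U\ne\emptyset}\|f_U\|^2$, the sum of the influences of the $A$'s is $\sum_U|U|\,\|f_U\|^2$, and $W_S(f)=\sum_{|U|=1}\|f_U\|^2$. The first inequality holds because $2\le|U|+\1_{|U|=1}$ for $U\neq\emptyset$. The other two hold because $W_S(f)$ is the squared norm of an orthogonal projection of $f$ that kills constants.
\end{proof}

The main work, done in Sections~\ref{sec:smooth} and~\ref{sec:spread}, is the following estimate.

\begin{proposition}\label{prop:main}
Assume \eqref{eq:range}. Let $S$ be an interior $n$-slab, and let $\Phi$ be nondecreasing and $1$-Lipschitz. Then
\[
W_S(\Phi(T))\le Cn/q+\Xi,
\]
where $\Xi\ge0$ is a random variable with negligible expectation.
\end{proposition}

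\begin{proof}[Proof of Theorem~\ref{thm:func}]
Write $f=\Phi(T)$, let $\mathcal A$ be the event $\dist(T,J)\le N^{0.46}$, and let $V(r)=\sum_SI_S(f)$, the sum running over all $r$-slabs. Let $\gamma$ be the geodesic from $0$ to $x$. Resampling $\omega_e$ can increase $f$ only if $e\in\gamma$ and $\mathcal A$ holds, and then by at most $b-a$. Hence the Efron--Stein inequality gives, for any set $S$ of edges,
\begin{equation}\label{eq:ES}
I_S(f)\le(b-a)^2\,\E\big[|\gamma\cap S|\,\1_{\mathcal A}\big].
\end{equation}
In particular, $\var f\le V(r)\le CN\prob(\mathcal A)$ for every $r$.

Now let $\ell,n$ satisfy \eqref{eq:range}. We claim that
\begin{equation}\label{eq:recursion}
V(n)\le\frac12V(\ell)+\frac{CN}q\,\prob(\mathcal A)+Ce^{-cL}.
\end{equation}
On $\G$, Lemma~\ref{lem:walk} shows that $\gamma$ has at most $Cn$ edges outside the interior $n$-slabs. By \eqref{eq:ES}, the remaining slabs therefore contribute at most $Cn\prob(\mathcal A)$ to $V(n)$, up to a negligible term. There are at most $dN/n$ interior slabs. By Lemma~\ref{lem:hoeffding}, it suffices to prove for each of them that
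\begin{equation}\label{eq:local}
\E W_S(f)\le\frac{Cn}q\,\prob(\mathcal A)+Ce^{-cL}.
\end{equation}

Suppose that $\omega,\omega'\in\G$ agree outside $S$. On the geodesic for $\omega$, let $p$ be the first vertex at level $S^-$ and $p'$ the last vertex at level $S^+$. The parts before $p$ and after $p'$ avoid $S$, and $|p'-p|\le2n$. Replace the middle part by the geodesic from $p$ to $p'$ for $\omega'$. By \eqref{eq:good} and symmetry,
\begin{equation}\label{eq:resample}
|T(\omega')-T(\omega)|\le2L\sqrt{2n}<N^{0.46}.
\end{equation}

Let $\mathcal B$ be the event $\prob(\mathcal A\mid\omega_{S^c})\ge1/2$, so that $\prob(\mathcal B)\le2\prob(\mathcal A)$. On $\mathcal B$ we use Proposition~\ref{prop:main}. Off $\mathcal B$, take three copies $\omega,\omega',\omega''$ of the environment that are independent given $\omega_{S^c}$. If all three lie in $\G$ and $\omega''\notin\mathcal A$, then $f(\omega)=f(\omega')$ by \eqref{eq:resample}. Hence, off $\mathcal B$,
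\[
\tfrac12\,\prob\big(f(\omega)\ne f(\omega')\mid\omega_{S^c}\big)\le3\,\prob(\G^c\mid\omega_{S^c}),
\]
and so $W_S(f)\le\var(f\mid\omega_{S^c})\le CN^2\prob(\G^c\mid\omega_{S^c})$. This proves \eqref{eq:local} and \eqref{eq:recursion}.

There are at least $c\log N/\log q\ge c'\sqrt{\log N}$ consecutive powers of $q^{85}$ between $N^{0.6}$ and $N^{0.9}$. Iterating \eqref{eq:recursion} along them gives
\[
\var f\le CN\big(2^{-c'\sqrt{\log N}}+q^{-1}\big)\prob(\mathcal A)+Ce^{-cL}.\qedhere
\]
\end{proof}

\section{Smooth Approximation of the Passage Time}\label{sec:smooth}

In this section and the next, $\ell$, $n$ and the interior $n$-slab $S$ are fixed. Our goal here is to approximate $T$, to within $\sqrt n/q$, by a free energy that behaves well under sideways translations. Put
\[
M=q^2,\qquad w=\frac n{q^{14}},\qquad R=\frac n{q^{82}},\qquad
\tau=\sqrt w=\frac{\sqrt n}{q^7},\qquad\kappa=q^3\tau.
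\]
We divide $S$ into $M$ \emph{zones}, which are $(n/M)$-slabs, numbered in increasing order of level. Each zone is divided into $w$-slabs, called \emph{windows}, and each window into $R$-slabs, called \emph{strips}. A strip consists of $q^3$ of the $\ell$-slabs. A window is \emph{inner} if it is neither the first nor the last one in its zone.

\subsection{The slack of a displacement}

\begin{definition}
For $z\in\R^d$ and $s\ge0$, let
\[
\Delta(z,s)=\mu(z+sy)+\mu(z-sy)-2\mu(z).
\]
The \emph{slack} of $z$ is $\sigma(z)=\max\{s\ge0:\Delta(z,s)\le\sqrt n\}$. The \emph{cost} of $z$ is
\[
\varphi(z)=\mu(z)-\kappa\log\sigma(z).
\]
\end{definition}

\begin{lemma}\label{lem:slack}
The slack has the following properties.
\begin{enumerate}
\item[(i)] If $\Delta(z,s)\le B$ and $B\ge\sqrt n$, then $\sigma(z)\ge s\sqrt n/B$.
\item[(ii)] $\sigma(z+ty)\ge\sigma(z)-|t|$ for all real $t$.
\item[(iii)] If $|z|\le3w$, then $c\sqrt n\le\sigma(z)\le Cw$. In particular, $1\le\sigma(z)\le N$.
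\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Delta(z,\cdot)$ is convex, nondecreasing and vanishes at $0$, which gives (i).

For (ii), let $\psi(r)=\mu(z+ry)$ and $s=\sigma(z)$. By symmetry we may assume $0\le t\le s$. By convexity, the increments of $\psi$ over $[-s,t-s]$ and over $[t-s,2t-s]$ are each at most $\psi(t)-\psi(0)$. Therefore
\[
\Delta(z+ty,s-t)=\psi(s)+\psi(2t-s)-2\psi(t)\le\psi(s)+\psi(-s)-2\psi(0)\le\sqrt n.
\]

Finally, (iii) follows from $2s\mu(y)-2\mu(z)\le\Delta(z,s)\le2s\mu(y)$.
\end{proof}

\subsection{Routes and their free energy}

A route will cross one window in each zone at a deterministic cost, and the rest of the way through the random environment.

\begin{definition}
A \emph{route} $\rho$ consists of the following data for each $k=1,\dots,M$: an inner window $I_k$ of zone $k$, called the $k$th \emph{seam}, and vertices $u_k,v_k\in\Lambda$ with
\[
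h(u_k)=I_k^-,\qquad h(v_k)=I_k^+,\qquad|v_k-u_k|\le3w.
\]
Write $\zeta_k=v_k-u_k$ and $m_k=I_k^-+w/2$. Put also $v_0=0$, $u_{M+1}=x$, $m_0=-\infty$ and $m_{M+1}=\infty$. For $0\le k\le M$, the $k$th \emph{piece} of $\rho$ is the fastest path from $v_k$ to $u_{k+1}$ among those whose edges have levels in $[m_k,m_{k+1})$. Let $T_k$ be its time. The \emph{energy} of $\rho$ is
\[
\En(\rho,\omega)=\sum_{k=0}^MT_k+\sum_{k=1}^M\varphi(\zeta_k).
\]
\end{definition}

Any two vertices are joined by a shortest lattice path whose levels stay within one of the interval spanned by their own levels. So the pieces exist and have at most $CN^2$ edges each. Different pieces of a route use disjoint sets of edges. The number of routes is at most $N^{CM}$. Define
\[
Z=\sum_\rho e^{-\En(\rho,\omega)/\tau},\qquad F=-\tau\log Z,\qquad
\pi_\omega(\rho)=Z^{-1}e^{-\En(\rho,\omega)/\tau}.
\]
Call a route \emph{low} if its energy exceeds the minimal energy by at most $\tau ML$. Let $\Gamma_\rho$ be the walk from $0$ to $x$ obtained by joining the pieces of $\rho$ with the geodesics from $u_k$ to $v_k$.

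\begin{lemma}\label{lem:approx}
For every $\omega$, the $\pi_\omega$-probability of the routes that are not low is negligible, and $|F-T|\le N^3$. On $\G$ we have $|F-T|\le\sqrt n/q$, and $T(\Gamma_\rho)\le T+\sqrt n$ for every low route $\rho$.
\end{lemma}

\begin{proof}
The probability in question is at most $N^{CM}e^{-ML}$. We also have
\begin{equation}\label{eq:softmin}
\min\En-C\tau M\log N\le F\le\min\En,
\end{equation}
and all energies are $O(MN^2)$ in absolute value. This gives the first sentence.

Assume $\G$. Choose an inner window in each zone, and let $u_k,v_k$ be the first vertices of the geodesic from $0$ to $x$ at levels $I_k^-,I_k^+$. By Lemma~\ref{lem:walk}(i) this is a route, and the part of the geodesic from $v_k$ to $u_{k+1}$ competes for the $k$th piece. Since $\varphi(\zeta_k)\le\mu(\zeta_k)$, \eqref{eq:good} gives
\[
\min\En\le T+ML\sqrt{3w}.
\]
Conversely, by \eqref{eq:good} and Lemma~\ref{lem:slack}(iii), every route satisfies
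\[
T\le T(\Gamma_\rho)\le\En(\rho,\omega)+M\big(L\sqrt{3w}+\kappa\log N\big).
\]
Each of $ML\sqrt w$, $M\kappa\log N$ and $\tau ML$ is at most $L\sqrt n/q^2$. Together with \eqref{eq:softmin}, this proves the remaining claims.
\end{proof}

Thus, on $\G$, Lemma~\ref{lem:walk} applies to $\Gamma_\rho$ for every low route $\rho$. In particular $|\zeta_k|\le2w$, and the route lies within distance $CN$ of the origin. Moreover, the part of $\Gamma_\rho$ between any two of its points $p,p'$ takes time at most $T(p,p')+\sqrt n$. For a slab $I\subset S$, let $p_I$ and $p_I'$ be the first vertices of $\Gamma_\rho$ at levels $I^-$ and $I^+$, and put $z_I=p_I'-p_I$.

The term $-\kappa\log\sigma$ in the cost makes a low route place each seam where the slack is nearly largest.

\begin{lemma}\label{lem:best}
Assume $\G$, and let $\rho$ be low. Then $\sigma(z_I)\le3\sigma(\zeta_k)$ for every inner window $I$ of zone $k$.
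\end{lemma}

\begin{proof}
Let $\tilde\rho$ be obtained from $\rho$ by replacing $(I_k,u_k,v_k)$ with $(I,p_I,p_I')$. By Lemma~\ref{lem:walk}(i), $|z_I|\le2w$, so $\tilde\rho$ is a route. The window $I$ is separated from the seams of the other zones by at least two windows. Hence the same lemma shows that $\Gamma_\rho$ visits $v_{k-1},p_I,p_I',u_{k+1}$ in this order. It also shows that the parts from $v_{k-1}$ to $p_I$ and from $p_I'$ to $u_{k+1}$ satisfy the level constraints for the two new pieces of $\tilde\rho$.

The part from $p_I$ to $p_I'$ takes time at least $\mu(z_I)-L\sqrt{2w}$, while $T(u_k,v_k)\le\mu(\zeta_k)+L\sqrt{2w}$. Therefore
\[
\En(\tilde\rho,\omega)\le\En(\rho,\omega)+3L\sqrt w-\kappa\log\frac{\sigma(z_I)}{\sigma(\zeta_k)}.
\]
Since $\rho$ is low, $\kappa\log(\sigma(z_I)/\sigma(\zeta_k))\le\tau ML+3L\tau\le\kappa$.
\end{proof}

\section{Delocalization of Random Routes}\label{sec:spread}

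In this section we prove Proposition~\ref{prop:main}. Given $\omega$, choose a random route $\rho$ with law $\pi_\omega$. We write $\prob'$ and $\E'$ for probability and expectation given $\omega_{S^c}$. In each strip we enclose the route in a convex cell. We show that no fixed point is likely to lie in that cell, and that this remains true after a typical $\ell$-slab is revealed.

\subsection{Cells and translations}

\begin{definition}
Let $Q$ be a strip that is not contained in a seam of $\rho$. Then $Q$ lies between two consecutive seams, or before the first, or after the last. Let $p,p'$ be the first vertices at levels $Q^-,Q^+$ on the corresponding piece. The \emph{cell} of $\rho$ at $Q$ is the convex set
\[
\cell_Q(\rho,\omega)=\big\{z\in\R^d:\mu(z-p)+\mu(p'-z)\le\mu(p'-p)+L^2\sqrt R\big\}.
\]
A cell is \emph{$t$-thin} if no two of its points differ by $ty$.
\end{definition}

By convexity, a $t$-thin cell contains at most one point of any progression $\{z+ity:i\in\Z\}$.

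Put $m=q^{30}$. A \emph{type} for the strip $Q$ is a triple $(I',I'',t)$. Here $I'$ is a window in a zone before that of $Q$, $I''$ is a window in a zone after that of $Q$, and $t\in[1,N]$ is a power of two. There are at most $Cq^{28}\log N$ types.

Suppose that $I'=I_j$ and $I''=I_k$ are seams of $\rho$. For $i\in\Z$, let $\rho^i$ be obtained from $\rho$ by adding $ity$ to each of the vertices
\[
v_j,\ u_{j+1},\ v_{j+1},\ \dots,\ v_{k-1},\ u_k.
\]
We call $\rho$ \emph{movable} for this type if, for all $|i|\le m$, $\rho^i$ is a route and
\begin{equation}\label{eq:movable}
\varphi(\zeta_j+ity)+\varphi(\zeta_k-ity)\le\varphi(\zeta_j)+\varphi(\zeta_k)+\tau.
\end{equation}
This condition does not involve $\omega$. Finally, set $\cell_Q^*=\cell_Q(\rho,\omega)$ if this cell is defined and there is a type $(I',I'',t)$ for which $\rho$ is movable and the cell is $t$-thin. Otherwise set $\cell^*_Q=\emptyset$.

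\begin{lemma}\label{lem:spread}
For every strip $Q$, every $z\in\Z^d$ and every value of $\omega_{S^c}$,
\[
\prob'(z\in\cell_Q^*)\le1/q.
\]
\end{lemma}

\begin{proof}
Fix a type $(I',I'',t)$. Let $\mathcal K$ be the set of routes that are movable for it and have no seam containing $Q$. Define
\[
X(\omega)=\sum_{\rho\in\mathcal K}e^{-\En(\rho,\omega)/\tau}\,
\1\{\cell_Q(\rho,\omega)\text{ is $t$-thin and contains }z\}.
\]
The contribution of this type to $\prob'(z\in\cell^*_Q)$ is at most $\E'[X/Z]$.

Let $H\subset S$ be the set of edges with level in $[(I')^-+w/2,\,(I'')^-+w/2)$. Define $\omega^i_e=\omega_{e+ity}$ for $e\in H$, and $\omega^i_e=\omega_e$ otherwise. Since $h(y)=0$, the maps $\omega\mapsto\omega^i$ form an action of $\Z$ that preserves $\prob'$. Hence $X_i=X(\omega^i)$ is a stationary sequence under $\prob'$.

Let $\rho\in\mathcal K$ and $|i|\le m$. Between the two seams, the pieces of $\rho^i$ in $\omega$ are the translates by $ity$ of the pieces of $\rho$ in $\omega^i$, and have the same times. The other pieces coincide. By \eqref{eq:movable},
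\[
\En(\rho^i,\omega)\le\En(\rho,\omega^i)+\tau,\qquad
\cell_Q(\rho^i,\omega)=\cell_Q(\rho,\omega^i)+ity.
\]
The map $\rho\mapsto\rho^i$ is injective, so
\[
X_i\le3\sum_{\tilde\rho}e^{-\En(\tilde\rho,\omega)/\tau}\,
\1\{\cell_Q(\tilde\rho,\omega)\text{ is $t$-thin and contains }z+ity\},
\]
where the sum is over all routes whose cell at $Q$ is defined. Each $\tilde\rho$ contributes for at most one $i$. Therefore $\sum_{|i|\le m}X_i\le3Z$.

With the convention $0/0=0$, we have
\[
\sum_{i=0}^m\frac{X_i}{\sum_{|i'-i|\le m}X_{i'}}\le\sum_{i=0}^m\frac{X_i}{X_0+\dots+X_m}\le1.
\]
By stationarity, all terms on the left have the same expectation. It follows that $\E'[X/Z]\le3/(m+1)$. Summing over the types gives $Cq^{-2}\log N\le1/q$.
\end{proof}

\subsection{Most of a low route lies in its cells}

For $e\in S$, let $Q(e)$ be the strip containing $e$, and fix an endpoint $z_e$ of $e$.

\begin{lemma}\label{lem:cover}
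Assume $\G$, and let $\rho$ be low. Then $z_e\in\cell^*_{Q(e)}$ for all but $Cn/q$ of the edges $e\in S$ that lie on pieces of $\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:walk}(ii), we may discard any family of zones, windows and strips of total thickness at most $Cn/q$.

Write $\sigma_k=\sigma(\zeta_k)$. Call zone $k$ \emph{regular} if there are $j<k<j'$ with $\sigma_j,\sigma_{j'}\ge\sigma_k/2$. If no such $j$ exists, then $\sigma_k$ is more than twice all its predecessors. Since $1\le\sigma_k\le N$, this happens at most $1+\log_2N$ times, and the same holds for $j'$. We discard the irregular zones, whose total thickness is at most $Cn\log N/q^2$. In every zone we also discard the first window, the last window, the seam, and the window following the seam. These have total thickness at most $4Mw\le n/q$.

Fix a regular zone $k$, with $j,j'$ as above. Let $t$ be the power of two with
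\begin{equation}\label{eq:t}
q^{-39}\sigma_k\le t<2q^{-39}\sigma_k.
\end{equation}
By Lemma~\ref{lem:slack}(iii), $1\le t\le N$.

\medskip\noindent\textbf{Step 1: the route is movable for $(I_j,I_{j'},t)$.}
Let $\psi(r)=\mu(\zeta_j+ry)+\mu(\zeta_{j'}-ry)$, a convex function of $r$, and let $Y=u_{j'}-v_j$. The points $u_j,v_j,u_{j'},v_{j'}$ occur on $\Gamma_\rho$ in this order, at mutual distances at most $2n$. By \eqref{eq:good} and Lemma~\ref{lem:approx}, for every real $r$,
\begin{align*}
\psi(0)+\mu(Y)&\le T(u_j,v_j)+T(v_j,u_{j'})+T(u_{j'},v_{j'})+CL\sqrt n\\
&\le T(u_j,v_{j'})+CL\sqrt n\\
&\le\mu(v_{j'}-u_j)+CL\sqrt n\ \le\ \psi(r)+\mu(Y)+CL\sqrt n.
\end{align*}
Thus $\psi\ge\psi(0)-CL\sqrt n$ everywhere. Put $s=\sigma_k/2$. The definition of the slack gives $\psi(s)+\psi(-s)\le2\psi(0)+2\sqrt n$. Combining the two bounds, we get $\psi(\pm s)\le\psi(0)+CL\sqrt n$.

Let $\theta=4q^{-9}$ and $|i|\le m$. By \eqref{eq:t}, $|it|\le\theta s$, so convexity gives
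\[
\psi(it)\le\psi(0)+C\theta L\sqrt n.
\]
By Lemma~\ref{lem:slack}(ii), the slacks of $\zeta_j+ity$ and $\zeta_{j'}-ity$ are at least $(1-\theta)\sigma_j$ and $(1-\theta)\sigma_{j'}$. The total cost of the two seams therefore increases by at most $C\theta L\sqrt n+4\theta\kappa\le\tau$. Also $|it|\le\theta s\le w$, so $\rho^i$ is a route.

\medskip\noindent\textbf{Step 2: most cells are $t$-thin.}
Let $I$ be a window of zone $k$ that has not been discarded. By Lemma~\ref{lem:walk}(i), $\Gamma_\rho$ first reaches each level from $I^-$ to $I^+$ while on the piece that crosses $I$. Hence, for each strip $Q\subset I$, the points $p,p'$ defining $\cell_Q$ are $p_Q,p_Q'$. We have $z_I=\sum_{Q\subset I}z_Q$ and $|z_Q|\le2R$. By \eqref{eq:good} and Lemma~\ref{lem:approx},
\begin{equation}\label{eq:sum}
\sum_{Q\subset I}\mu(z_Q)\le T(p_I,p_I')+\sqrt n+\frac wRL\sqrt{2R}\le\mu(z_I)+\frac{CLw}{\sqrt R}.
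\end{equation}

Let $\mathcal H$ be the set of strips in $I$ whose cells are not $t$-thin. If $z$ and $z+ty$ both lie in $\cell_Q$, then
\begin{align*}
\mu(z_Q+ty)&\le\mu(z+ty-p_Q)+\mu(p'_Q-z),\\
\mu(z_Q-ty)&\le\mu(z-p_Q)+\mu(p'_Q-z-ty).
\end{align*}
Adding these shows that $\Delta(z_Q,t)\le2L^2\sqrt R$ for $Q\in\mathcal H$. By the triangle inequality,
\[
\mu\big(z_I\pm|\mathcal H|ty\big)\le\sum_{Q\in\mathcal H}\mu(z_Q\pm ty)+\sum_{Q\subset I,\ Q\notin\mathcal H}\mu(z_Q).
\]
Together with \eqref{eq:sum}, this gives $\Delta(z_I,|\mathcal H|t)\le3L^2w/\sqrt R$. The right-hand side exceeds $\sqrt n$, so Lemmas~\ref{lem:slack}(i) and~\ref{lem:best} yield
\[
3\sigma_k\ge\sigma(z_I)\ge\frac{|\mathcal H|\,t\,\sqrt{nR}}{3L^2w}.
\]
Using \eqref{eq:t} and $\sqrt{R/n}=q^{-41}$, we obtain $|\mathcal H|\le9L^2q^{-2}\,w/R\le w/(qR)$. We discard the strips in $\mathcal H$, for every such window $I$. By Step~1, $\cell^*_Q=\cell_Q$ for every remaining strip.

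\medskip\noindent\textbf{Step 3: the route lies in the remaining cells.}
Let $Q$ be a remaining strip. A geodesic from $p_Q$ to $p_Q'$ has at most $CR$ edges, and $Q$ is at least $w/2$ levels away from the ends of the range allowed for its piece. So the part of the piece between $p_Q$ and $p'_Q$ is itself a geodesic. By \eqref{eq:good}, every vertex $z$ on it satisfies
\[
\mu(z-p_Q)+\mu(p_Q'-z)\le T(p_Q,p_Q')+CL\sqrt R\le\mu(z_Q)+CL\sqrt R,
\]
and thus lies in $\cell_Q$.

Any other edge of $\Gamma_\rho$ in $Q$ is traversed after $p_Q'$, so its level is at least $Q^+-N^{0.55}$. There are at most $CN^{0.55}$ such edges in each strip, and at most $Cq^{82}N^{0.55}\le n/q$ in all.
\end{proof}

\subsection{The sum of squared influences}

For an $\ell$-slab $A$ in a strip $Q$, let $\delta_A$ be the total variation distance between the law of $\cell^*_Q$ given $(\omega_{S^c},\omega_A)$ and its law given $\omega_{S^c}$.

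\begin{lemma}\label{lem:info}
For every strip $Q$ and every value of $\omega_{S^c}$, we have $\sum_{A\subset Q}\E'\delta_A\le q^2$.
\end{lemma}

\begin{proof}
We work under $\prob'$ and use standard facts on entropy~\cite{CT}. A nonempty $\cell_Q^*$ is determined by two vertices within distance $CN^2$ of the origin, so $\cell_Q^*$ has entropy at most $C\log N$. Let $\iota_A$ be the mutual information between $\cell_Q^*$ and $\omega_A$. The variables $\omega_A$ are independent, and so $\sum_{A\subset Q}\iota_A\le C\log N$. Pinsker's inequality gives $\E'\delta_A\le\sqrt{\iota_A}$. Since $Q$ contains $q^3$ slabs $A$, the sum is at most $(Cq^3\log N)^{1/2}\le q^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemmas~\ref{lem:hoeffding} and~\ref{lem:approx},
\[
W_S(\Phi(T))\le2W_S(\Phi(F))+2n/q^2+2N^6\,\prob'(\G^c).
\]
It remains to bound $W_S(\Phi(F))$.

Suppose that $\omega'$ differs from $\omega$ only at $e$. The energy of a route can increase only if $e$ lies on one of its pieces for $\omega$, and then by at most $b-a$. The free energy is a concave function of the energies, with gradient $\pi_\omega$. Hence
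\[
\Phi(F(\omega'))-\Phi(F(\omega))\le(b-a)\,\pi_\omega(e\text{ lies on a piece of }\rho).
\]
For $e$ in an $\ell$-slab $A\subset S$, let
\[
\alpha_e=\prob(e\text{ lies on a piece of }\rho\mid\omega_{S^c},\omega_A).
\]
Averaging the previous inequality shows that changing $\omega_e$ increases $\E[\Phi(F)\mid\omega_{S^c},\omega_A]$ by at most $(b-a)\alpha_e$. The Efron--Stein inequality in each $A$ now gives
\begin{equation}\label{eq:squares}
W_S(\Phi(F))\le(b-a)^2\sum_{e\in S}\E'\alpha_e^2.
\end{equation}

Say that $e$ is \emph{covered} if $\G$ holds, $\rho$ is low, $e$ lies on a piece of $\rho$, and $z_e\in\cell^*_{Q(e)}$. Let $\beta_e\le\alpha_e$ be the probability of this event given $(\omega_{S^c},\omega_A)$. Then $\alpha_e^2\le2\beta_e^2+2(\alpha_e-\beta_e)$. The pieces of a route have at most $N^3$ edges in total, so Lemmas~\ref{lem:approx} and~\ref{lem:cover} give
\[
\sum_{e\in S}\E'(\alpha_e-\beta_e)\le Cn/q+N^3\big(\prob'(\G^c)+Ce^{-cL}\big).
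\]
By Lemma~\ref{lem:walk}(ii), $\sum_{e\in A}\beta_e\le C\ell$. By Lemma~\ref{lem:spread}, $\beta_e\le1/q+\delta_A$ for $e\in A$. Therefore, using Lemma~\ref{lem:info},
\[
\sum_{e\in S}\E'\beta_e^2\le C\ell\sum_{A\subset S}\big(1/q+\E'\delta_A\big)
\le C\ell\Big(\frac n{\ell q}+\frac nR\,q^2\Big)\le\frac{Cn}q.
\]
Substituting into \eqref{eq:squares} proves the proposition, with $\Xi=CN^6(\prob'(\G^c)+e^{-cL})$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:func} and~\ref{thm:var}.

\section{Concentration and the Shape Theorem}\label{sec:conc}

We first derive concentration around the mean from Theorem~\ref{thm:func}. We then compare the mean with the time constant, by a short version of Alexander's argument~\cite{Alexander}.

\begin{lemma}\label{lem:mean}
There is $c_1>0$ such that for all $x$ with $N=|x|\ge2$,
\[
\prob\Big(|T(0,x)-\E T(0,x)|\ge\sqrt N\,e^{-c_1\sqrt{\log N}}\Big)\le Ce^{-c\log^2N}.
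\]
\end{lemma}

\begin{proof}
Let $s^2=4CNe^{-c\sqrt{\log N}}$, with the constants of Theorem~\ref{thm:func}. For large $N$ we have $s\ge N^{0.46}$. Let $t_0$ be a median of $T=T(0,x)$. For $t\ge t_0$, apply the theorem with $J=[t,t+s]$ and $\Phi(r)=\min\{(r-t)_+,s\}$. Since
\[
\var\,\Phi(T)\ge s^2\,\prob(T\le t)\,\prob(T\ge t+s)\ge\tfrac12s^2\,\prob(T\ge t+s),
\]
we obtain
\[
\prob(T\ge t+s)\le\tfrac12\,\prob(T\ge t-s)+Ce^{-cL}.
\]
Iterating $\lceil L\rceil$ times shows that $\prob(T\ge t_0+3Ls)$ is negligible. The same argument with $J=[t-s,t]$ and $t\le t_0$ shows that $\prob(T\le t_0-3Ls)$ is negligible. Finally, $|\E T-t_0|\le\sqrt{2\var\,T}\le Cs$, and the factor $L$ is absorbed by decreasing the constant in the exponent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
Write $\bar T(z)=\E T(0,z)$. This function is subadditive, and $\bar T\ge\mu$. By Lemma~\ref{lem:mean}, it suffices to prove the upper bound on $\bar T(x)-\mu(x)$ for large $N=|x|$. Let
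\[
\eta=e^{-(c_1/2)\sqrt{\log N}},\qquad r=\lceil\eta N\rceil\ge\sqrt N.
\]
Every geodesic from $0$ to $Nx$ has at most $C_0N^2$ edges, for some constant $C_0$. By Theorem~\ref{thm:KA}, Lemma~\ref{lem:mean} and a union bound, there is an environment in which $T(0,Nx)\le N\mu(x)+LN$ and
\[
T(u,v)\ge\bar T(v-u)-\eta\sqrt r
\qquad\text{whenever }|u|,|v|\le C_0N^2\text{ and }|v-u|=r.
\]

Cut a geodesic from $0$ to $Nx$ in this environment each time it first reaches distance $r$ from the previous cut. This gives increments $\xi_1,\dots,\xi_k$ with sum $Nx$, where $k\le CN^2/r$. All of them have norm $r$, except that the last may be shorter. Hence
\[
\frac1N\sum_i\bar T(\xi_i)\le\mu(x)+L+\frac{k\eta\sqrt r+Cr}N\le\mu(x)+C\sqrt r.
\]

Now minimize $\sum_z\lambda_z\bar T(z)$ over all representations $x=\sum_z\lambda_zz$, where $\lambda_z\ge0$ and $z$ ranges over lattice vectors with $0<|z|\le r$. We have just shown that the minimum is at most $\mu(x)+C\sqrt r$. It is attained at a vertex of the feasible polyhedron, where at most $d$ coefficients are nonzero. For such a minimizer, put $x'=x-\sum_z\lfloor\lambda_z\rfloor z$. Then $x'\in\Z^d$ and $|x'|\le dr$. Theorem~\ref{thm:KA} and the triangle inequality for $\mu$ give
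\[
\bar T(x')\le\mu(x')+C\sqrt r\log N\le\sum_z(\lambda_z-\lfloor\lambda_z\rfloor)\bar T(z)+C\sqrt r\log N.
\]
By subadditivity,
\[
\bar T(x)\le\sum_z\lfloor\lambda_z\rfloor\bar T(z)+\bar T(x')\le\mu(x)+C\sqrt r\log N.
\]
Since $\sqrt r\log N\le C\sqrt Ne^{-c\sqrt{\log N}}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shape}]
The probabilities in Theorem~\ref{thm:conc} are summable over $\Z^d$. So almost surely, $|T(0,z)-\mu(z)|\le|z|^{1/2}e^{-c\sqrt{\log|z|}}$ for all but finitely many $z$. If $\min\{T(0,z),\mu(z)\}\le t$, then $|z|\le t/a$. After decreasing $c$, it follows for all large $t$ that every such $z$ satisfies $|T(0,z)-\mu(z)|\le r(t)$. This gives both inclusions.
\end{proof}

\section{Open Problems}\label{sec:open}

The proof suggests the following questions.
\begin{enumerate}
\item Is $\var\,T(0,x)\le|x|^{1-c}$ for large $|x|$? In \eqref{eq:recursion}, each halving of $V$ uses a factor $q^{85}$ in scale and creates an error $N/q$. Balancing these is what produces $\sqrt{\log N}$. A polynomial bound would follow if the recursion held for a bounded ratio $n/\ell$, with an error that is a small multiple of $V(\ell)$ rather than of $N$.

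\item We used the bounds $a\le\omega_e\le b$ to control the lengths of nearly optimal walks and the effect of resampling an edge. Do our results hold for the general distributions treated in~\cite{DHS14,DHS15}?

\item It would be interesting to have the corresponding bounds for last-passage percolation and directed polymers with general weights. There a translated route must also respect the cone of allowed directions.

\item Our argument gains a factor of two at each of many scales, in a product space with no useful hypercontractive constant. Is there a general inequality for influences in nested product spaces that contains both this mechanism and the logarithmic gain of~\cite{Tal94}?
\end{enumerate}

\end{document}
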